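\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{i\partial\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\begin{document}
\title{Singular Special Lagrangian Submanifolds of Compact Calabi-Yau Manifolds via Group Action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct compact Special Lagrangian (SLag) submanifolds with isolated conical singularities in compact Ricci-flat Kahler manifolds of holonomy $SU(n)$, for $n=3,6,9,15,27$. For $n=3$ the singularities are Harvey-Lawson $T^2$-cones, and for an open set of polarized Calabi-Yau structures the homology class contains no smooth SLag submanifold. For $n=6$ this holds for an open set of all Calabi-Yau structures, and the class has no smooth volume minimizer for any nearby Riemannian metric. The submanifolds come from the moment map of a group that acts on a magnified piece of the manifold.
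\end{abstract}

\section{Introduction}
Our aim is to find singular SLag submanifolds in compact Calabi-Yau manifolds, and to show that their singularities can be unavoidable. A Calabi-Yau structure on a compact manifold will always include a Ricci-flat Kahler form $\omega$ and a holomorphic volume form $\Omega$. A SLag submanifold is one on which $\omega$ and $Im\,\Omega$ vanish, once the phase of $\Omega$ is suitably chosen. It is calibrated by $Re\,\Omega$, and so it minimizes volume in its homology class \cite{HL}. A SLag cycle is a calibrated integral cycle. We use the following notion from \cite{J2}:
\begin{dfn}
A compact set $L$ is a SLag submanifold with conical singularities if there is a finite set $S\subset L$ such that

i) $L-S$ is a smooth SLag submanifold.

ii) In Darboux coordinates at a point of $S$, $L$ is a normal graph over a SLag cone with smooth link, of a vector field which is $O(|z|^{1+\delta})$, with one derivative $O(|z|^{\delta})$, for some $\delta>0$.
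\end{dfn}
Joyce developed the regularity, deformation and desingularization theory of these objects (see the survey \cite{J5}). Two basic questions about them seem to have remained open.

\medskip
A) Does a compact Calabi-Yau manifold with holonomy $SU(n)$, $n\geq 3$, ever contain one whose cones are not unions of planes?

B) For a generic Calabi-Yau structure, is a homology class that contains a SLag cycle also represented by a smooth SLag submanifold?
\medskip

The examples of conical singularities that we know are of other kinds. Many are non-compact \cite{HL,Pa}. Dimler and Gaia \cite{DG} recently joined prescribed cones into a connected SLag submanifold of $\C^n$ with boundary. One can also give up the Ricci-flat condition, or take complex Lagrangian subvarieties of a hyperkahler manifold. For holonomy $SU(n)$, Hein and Sun \cite{HS} proved that the vanishing cycle of a node is a SLag sphere, which is smooth. Liu \cite{Liu} found area-minimizing cycles whose singularities survive all perturbations of the metric, but his metrics are built for that purpose.

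We answer A) positively and B) negatively. Let $n$ be $3,6,9,15$ or $27$, and let $\Sigma$ be respectively
\[ T^2,\quad SU(3)/SO(3),\quad SU(3),\quad SU(6)/Sp(3),\quad E_6/F_4 .\]
\begin{thm}
There is a simply connected projective $n$-fold $M$, with a Ricci-flat Kahler metric of holonomy $SU(n)$, which contains a compact SLag submanifold $L_M$ with exactly two conical singularities. Both have link $\Sigma$, and $L_M$ is homeomorphic to the suspension of $\Sigma$.

For $n\geq 6$ it persists, with the same cones, under all small deformations of the Calabi-Yau structure. For $n=3$ it persists under all small polarized deformations, i.e. those in which $[\omega]$ stays proportional to the hyperplane class.
\end{thm}
\begin{thm}
One can choose $M$ in Theorem 1 so that the class $\gamma=[L_M]\in H_n(M,\mathbb{Z})$ has the following property.

i) If $n=3$, then for all sufficiently small polarized deformations $\gamma$ contains no smooth SLag submanifold.

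ii) If $n=6$, then for every Riemannian metric in a $C^\infty$-neighbourhood of the Ricci-flat one, no smooth submanifold minimizes volume among the integral cycles in $\gamma$. So for an open set of Calabi-Yau structures $\gamma$ contains a SLag cycle but no smooth SLag submanifold.

In both statements the submanifolds may be immersed.
\end{thm}
The starting point is an idea of Goldstein \cite{Go}, found independently by Gross \cite{Gr}. If a group preserves $\omega$ and $\Omega$, then contracting $\Omega$ with its generators gives a holomorphic volume form on the symplectic reduction. When the reduction is a complex curve, this form is locally $d\Phi$, and level curves of $Im\,\Phi$ lift to SLag submanifolds. A manifold of holonomy $SU(n)$ that is compact has no Killing fields, but a magnified piece of it can converge to a space with many.

In Section 2 we apply the reduction to five affine varieties. Each contains a single compact SLag cycle, up to multiplicity, and this cycle has two stable conical points. For $n=3$ the variety is one of the smoothings of toric singularities considered in \cite{Gr}.

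In Section 3 we show that these varieties, with invariant metrics, are limits of magnified pieces of compact Calabi-Yau manifolds. We rely on \cite{HS} and \cite{CH}, and the gluing follows the pattern of \cite{BR,Sp,HS}.

In Section 4 we prove Theorem 1 by means of Joyce's deformation theorem, and then Theorem 2. For $n=6$ the obstruction to smoothness is cobordism, an idea that goes back to Thom and is used in \cite{Liu}. For $n=3$ it is a sign, which we extract from Imagi's classification \cite{Im}.

\section{Group action on the local model}
Let $a\in\{0,1,2,4,8\}$ and $n=3a+3$. Let $\mathcal{J}\simeq\C^n$ be the complexification of $\R^3$ if $a=0$, and otherwise of the Hermitian $3\times3$ matrices over the real division algebra of dimension $a$. It has a unit $I$, a cubic form $\det$ and a quadratic adjugate $X\mapsto X^{\#}$. Let $H$ be the identity component of the group of linear maps preserving $\det$, and let $K\subset H$ consist of its unitary elements. For $a=0$ we add to $K$ the cyclic permutations of the coordinates. The orbit $K\cdot I$ is the manifold $\Sigma$ of the Introduction.

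Put $E=\C\oplus\mathcal{J}\oplus\mathcal{J}\oplus\C$, with first and last coordinates $p_0,p_\infty$. Let $V\subset\mathbb{P}(E)$ be the closure of the image of
\[ X\mapsto[1:X:X^{\#}:\det X]. \]
Thus $V$ is $(\mathbb{P}^1)^3$, the Lagrangian Grassmannian $LG(3,6)$, the Grassmannian $G(3,6)$, the spinor variety of dimension 15, or $E_7/P_7$. We need these standard facts (see \cite{LM}):

\medskip
1) $V$ is a projectively normal orbit of a semisimple group $G\subset GL(E)$, which contains $H$. Its canonical bundle is $\mathcal{O}(-2a-2)$.

2) The linear form $\ell=p_0+p_\infty$ is invariant under $H$ and $K$, and its $\C^*\times G$-orbit in $E^*$ is open. The divisor $D=V\cap\{\ell=0\}$ is smooth.

3) Each set $\{\det X=c\}$, $c\neq0$, is one $H$-orbit.

4) The open sets $\{p_0\neq0\}$ and $\{p_\infty\neq0\}$ of $V$ are copies of $\mathcal{J}$, with coordinates $X$ and $X^{-1}$. We call their origins $0$ and $\infty$.
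\medskip

Our local model is the affine variety $A=V-D$. By 1) it has the invariant holomorphic volume form
\[ \Omega_A=c\,\frac{dX}{(1+\det X)^{2a+2}} ,\]
where $dX$ is a constant volume form on $\mathcal{J}$ and $c\neq0$. The function $w=p_0/\ell=(1+\det X)^{-1}$ is invariant and holomorphic on $A$.

Choose $\xi_1,\ldots,\xi_{n-1}$ in the Lie algebra of $K$ whose vector fields give a basis of $T_I\Sigma$. On the line $X=\zeta I$ the contraction $i_{\xi_1}\ldots i_{\xi_{n-1}}\Omega_A$ is a constant times $\zeta^{n-1}(1+\zeta^3)^{-2a-2}d\zeta$. Since $w=(1+\zeta^3)^{-1}$ there, this is a constant times
\begin{equation}\label{red}
 d\Phi=w^a(1-w)^a\,dw ,
\end{equation}
where $\Phi$ is a real polynomial in $w$. We fix the argument of $c$ so that the last constant is real. Define
\[ L=\{sU : s\geq0,\ U\in\Sigma\}\cup\{\infty\}\subset A .\]
It is the suspension of $\Sigma$, and $w$ maps it onto $[0,1]$, with $w(0)=1$ and $w(\infty)=0$.

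Let $\Gamma\subset\mathcal{J}$ be the cone over $\Sigma$. For $a=0$ it is the Harvey-Lawson cone $\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\geq0\}$. A SLag cone in $\C^n$ with connected link is \emph{stable} if every homogeneous harmonic function on it of degree in $[0,2]$ is a constant, a linear function, or a moment map of $SU(n)$. The cone $\Gamma$ is stable, by \cite{J2} for $a=0$ and by Ohnita \cite{Oh} for $a\geq1$.

For the rest of this section $\omega=\dd\varphi$ is any Kahler form on $A$ with a $K$-invariant potential. It has an equivariant moment map $\mu$, whose components are proportional to $d^c\varphi(\xi)$.
\begin{lem}
$L$ is a SLag submanifold of $(A,\omega,\Omega_A)$ with conical singularities at $0$ and $\infty$, both modelled on $\Gamma$.
\end{lem}
{\bf Proof:} The stabilizer of $I$ in $K$ fixes no non-zero vector of the Lie algebra. By equivariance $\mu=0$ on the line $\C I$, hence on its $K$-orbit, and at $\infty$. So $i_\xi\omega=d\mu_\xi$ vanishes on $L$ for every generator $\xi$. The orbits have codimension one in $L$, so $L$ is Lagrangian. It is Special by (\ref{red}), because $w$ is real on it.

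In the coordinate $X$ the set $L$ is exactly $\Gamma$. The same is true in the coordinate $X^{-1}$, since inversion preserves $\Sigma$. The group $K$ acts irreducibly on the tangent spaces at $0$ and $\infty$, so the metric there is a multiple of the standard one. Darboux coordinates differ from the given ones by $O(|z|^2)$. \hfill Q.E.D.

\medskip
We orient $L$ by $Re\,\Omega_A$.
\begin{lem}
Every compactly supported SLag cycle $T$ in $(A,\omega,\Omega_A)$, of the same phase as $L$, is a multiple of $L$.
\end{lem}
{\bf Proof:} For a generator $\xi$ the form $i_\xi Im\,\Omega_A$ is closed, so $T$ annihilates $d\mu_\xi\wedge i_\xi Im\,\Omega_A$. On a SLag plane this $n$-form is $|\xi^\perp|^2$ times the volume form, times a non-zero factor of fixed sign. Hence $\xi$ is tangent to $T$ almost everywhere. So $T$ is invariant under the identity component $K^0$, and $d\mu$ vanishes on its tangent planes.

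If $a\geq1$ then $K$ is semisimple, and $\omega(\xi,\eta)=0$ for all generators gives $\mu=0$ on the support of $T$. If $a=0$, the restriction of $T$ to $\mu^{-1}(B)$ is a cycle for every open set $B$. Non-zero calibrated cycles in a compact set have mass bounded from below, so $\mu$ takes finitely many values on the support. We treat these one at a time. Thus we may assume $\mu=m$ on $T$, with $m=0$ if $a\geq1$.

The form $\Omega_A$ vanishes on the complex hypersurfaces $w=0$ and $w=1$, so they carry no mass of $T$. Every other fiber of $w$ is an $H$-orbit. It meets $\mu^{-1}(m)$ in at most one $K^0$-orbit, by the convexity of $\varphi$ along the imaginary one-parameter subgroups (see \cite{AL}). So away from $w=0,1$ the level set $\mu^{-1}(m)$ is a $\Sigma$-bundle over an open subset of the $w$-plane, and $T$ is the lift of an integral 1-cycle. By (\ref{red}) this 1-cycle runs along level curves of $Im\,\Phi$, with constant multiplicity on each.

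Such a curve is bounded, and $Re\,\Phi$ is strictly monotone on it. So it joins $0$ to $1$. Two different curves of this kind would enclose a region on which $Im\,\Phi$ is constant. Hence $T$ is a multiple of the lift of the interval $(0,1)$. If $m=0$ this lift is $L$.

Finally let $a=0$ and suppose that $T\neq0$. Near a free orbit $\mu^{-1}(m)$ is a smooth $T^2$-bundle over a disc in the $w$-plane. Since $T$ has no boundary, both ends of the lift must tend to orbits that are not free. In $A$ these lie on the three coordinate axes through $0$, where $w=1$, and on the three axes through $\infty$, where $w=0$. Let $\chi_1,\chi_2,\chi_3$ be the weights of $T^2$ at $0$. They sum to zero, and the weights at $\infty$ are $-\chi_i$. Up to an overall sign, $\mu$ maps the axes through $0$ into the rays spanned by the $\chi_i$, and the axes through $\infty$ into the opposite rays. These have only the origin in common, so $m=0$. \hfill Q.E.D.

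\section{Compact Calabi-Yau manifolds}
Let $\widehat V\subset E$ be the affine cone over $V$. Put $A_t=\widehat V\cap\{\ell=t\}$. Then $A_1=A$, $A_t=tA$ for $t\neq0$, and $C=A_0$ is the cone over $D$. The forms $t^{2a+1}\Omega_A$ on $A_t$ extend to a holomorphic family, with limit a volume form $\Omega_C$ on $C-0$ of weight $2a+1$.

Let $Y\subset\mathbb{P}(\C\oplus E)$ be the projective cone over $V$, with coordinates $[q:p]$. Let $d=2a+3$, and let $f$ be a general form of degree $d$ on $E$. For small $t\geq0$ define
\begin{equation}\label{family}
 M_t=Y\cap\{q^{d-1}\ell(p)+f(p)=tq^d\} .
\end{equation}
The canonical bundle of $Y$ is $\mathcal{O}(-d)$, so residues give a family of holomorphic volume forms $\Omega_t$ on the $M_t$. The vertex of $Y$ is the origin of the chart $Y\cap\{q=1\}=\widehat V$.
\begin{lem}
i) There is an automorphism $\Psi$ of the germ $(\widehat V,0)$ which carries $M_t$ to $A_t$ for all small $t$.

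ii) $M_0$ is smooth away from the vertex. For small $t>0$ the manifold $M_t$ is smooth and simply connected, and its Ricci-flat Kahler metrics have holonomy $SU(n)$.
\end{lem}
{\bf Proof:} Write $\ell(p)+f(p)=\ell_p(p)$, where $\ell_p=\ell+d^{-1}df_p\in E^*$. The orbit of $\ell$ is open, so $\ell_p=\ell\circ g(p)$ for a holomorphic germ $g$ with values in $\C^*\times G$ and $g(0)=1$. Then $\Psi(p)=g(p)p$ is a local biholomorphism of $E$. It preserves $\widehat V$, and $\ell\circ\Psi=\ell+f$. This proves i).

The linear system spanned by $q^{d-1}\ell$ and all the forms $f$ has the vertex as its only base point. Bertini's theorem and i) now give the smoothness statements. For $t>0$, $M_t$ is a smooth ample divisor that misses the vertex, so it is a deformation of a general one. The complement of the vertex is a line bundle over $V$. By the Lefschetz theorem for quasi-projective varieties \cite{GM}, the projection $M_t\to V$ is an isomorphism on homotopy and cohomology groups in degrees below $n$. So $\pi_1(M_t)=1$ and $h^{k,0}=0$ for $0<k<n$. The statement on holonomy follows from the Beauville-Bogomolov decomposition. \hfill Q.E.D.

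\medskip
From now on we use $\Psi$ to identify $M_t$ with $A_t$ near the vertex. There $\Omega_t=h\,t^{2a+1}\Omega_A$ for a holomorphic function $h$ on $(\widehat V,0)$, and we normalize so that $h(0)=1$.

\subsection{The cone and the two limiting metrics}
The Fano manifold $D$ has a Kahler-Einstein metric. For $a=0$ it is the del Pezzo surface of degree six \cite{Siu,TY}. For $a\geq1$ it is a symmetric variety of Picard number one, and existence is proved in \cite{LPY}. The identity component of $Aut(D)$ is the image of $H$ (see \cite{Ru} for $a\geq1$). By \cite{BM}, some Kahler-Einstein metric is $K$-invariant, and all the others with the same scalar curvature are its images under $H$.

The Calabi ansatz turns such a metric into a Ricci-flat cone metric $\omega_C=\dd r^2$ on $C$, with
\[ r(sp)=|s|^{1/\kappa}r(p),\qquad \kappa=\frac{n}{2a+1}>\frac32 .\]
From here on a bound $O(r^\delta)$ includes the bounds $O(r^{\delta-k})$ on all $k$-th derivatives. The link of $C$ is an Einstein manifold of positive curvature. By the Lichnerowicz estimate,
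\begin{equation}\label{gap}
\mbox{no homogeneous harmonic function on $C$ has degree in $(0,1)$.}
\end{equation}

Let $\omega_{FS}$ be the Fubini-Study form. The variety $M_0$ has a unique Ricci-flat Kahler current $\omega_0=\omega_{FS}+\dd u_0$ with $u_0$ bounded, and it is smooth away from the vertex \cite{EGZ}. We use the following result \cite[Theorem 1.4]{HS}.

\medskip\noindent
{\em Suppose that a smoothable polarized Calabi-Yau variety has isolated singularities, each isomorphic to the vertex of a Ricci-flat cone over a Kahler-Einstein Fano manifold, embedded by a very ample root of its anticanonical bundle. Then at each of them there is a biholomorphism $P$ from a neighbourhood of the vertex such that $P^*\omega_0-\omega_C=O(r^\lambda)$ for some $\lambda>0$.}
\begin{lem}
After composing $\Psi$ with an element of $H$, we can choose $r$ to be $K$-invariant and such that near the vertex
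\[ \omega_0=\dd(r^2+\psi),\qquad \psi=O(r^{2+\lambda}),\qquad 0<\lambda<1 .\]
Moreover $r^2+\psi$ differs from a bounded local potential of $\omega_0$ by the real part of a polynomial.
\end{lem}
{\bf Proof:} By Lemma 3 the cited theorem applies to $M_0$, and we can regard $P$ as an automorphism of the germ $(C,0)$. Its linear part $P_1$ preserves $C$. We have $P_1^{-1}P(p)=p+O(|p|^2)$, which is a relative error $O(r^\kappa)$. So $\omega_0$ is asymptotic at a positive rate to $(P_1)_*\omega_C$. This is again a cone metric coming from a Kahler-Einstein metric on $D$. An element of $H$, which preserves $\widehat V$ and $\ell$, makes it $K$-invariant. We rename it $\omega_C$.

Now $\omega_0-\omega_C=\dd\psi_1$ with $\psi_1$ bounded and $\Delta\psi_1=O(r^\lambda)$. Decrease $\lambda$ so that $\lambda<1$ and no homogeneous harmonic function has degree in $(2,2+\lambda]$. Separation of variables gives $\psi_1=\psi_2+\psi$, where $\psi=O(r^{2+\lambda})$ and $\psi_2$ is a finite sum of homogeneous harmonic functions of degree at most $2$. Since $\dd\psi_2=O(r^\lambda)$, homogeneity forces $\dd\psi_2=0$. As $H^1(C-0,\R)=0$ and $C$ is normal, $\psi_2$ is the real part of a polynomial. \hfill Q.E.D.

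\medskip
Write $|\Omega|^2$ for $i^{n^2}\Omega\wedge\overline\Omega$, and let $\omega_0^n=c_0|\Omega_0|^2$. Then also $\omega_C^n=c_0|\Omega_C|^2$. Extend $r$ to a smooth, positive, $K$-invariant function on $\widehat V-0$ with the same homogeneity. Fix a retraction of a conical neighbourhood of $C-0$ in $\widehat V$ onto $C-0$, commuting with dilations. Put
\[ \ep=t^{1/\kappa} .\]
By scaling, for $r\gg\ep$ the retraction identifies $A_t$ with $C$, and the complex structures, the volume forms and the forms $\dd r^2$ agree up to a relative error $O((\ep/r)^\kappa)$.
\begin{lem}
There is a Ricci-flat Kahler form $\omega_A=\dd\varphi_A$ on $A$, with $\omega_A^n=c_0|\Omega_A|^2$, such that $\varphi_A$ is $K$-invariant and $\varphi_A=r^2+O(r^{1/2})$.
\end{lem}
{\bf Proof:} The function $r^2$ is strictly plurisubharmonic outside a compact subset of $A$. Take its regularized maximum with $|p|^{\delta}+N$, where $\delta<2/\kappa$ and $N$ is large. This gives an invariant Kahler potential $\varphi_1$ on $A$, equal to $r^2$ at infinity. The metric is asymptotically conical, and $c_0|\Omega_A|^2=e^F(\dd\varphi_1)^n$ with $F=O(r^{-3/2})$.

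By \cite[Theorem 2.1]{CH}, on an asymptotically conical Kahler manifold the equation $(\omega+\dd u)^n=e^F\omega^n$ with $F=O(r^{\beta})$, $-2<\beta<0$, has a solution $u=O(r^{\beta+2})$, provided that $\beta+2$ is not the degree of a homogeneous harmonic function on the cone. By (\ref{gap}) we can take $\beta=-3/2$. By \cite[Theorem 3.1]{CH}, cohomologous Ricci-flat metrics which have the same volume form and agree at infinity at a polynomial rate are equal. So $\omega_A$ is $K$-invariant, and we average its potential over $K$. \hfill Q.E.D.

\subsection{The metrics on $M_t$}
Let $\omega_t$ be the Ricci-flat Kahler form on $M_t$ in the class $[\omega_{FS}]$, and let $g_t$ be its metric. Extend $r$ to a function on $M_t$ which is comparable to $1$ away from the vertex. Then $r$ is bounded below by a fixed multiple of $\ep$. For small $t$ the map $p\mapsto tp$ embeds any given compact subset of $A$ in $M_t$.
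\begin{thm}
On each compact subset of $A$ we have
\[ \ep^{-2}\omega_t=\dd(\varphi_A+v_t),\qquad t^{-2a-1}\Omega_t=h(tp)\,\Omega_A ,\]
where $v_t\to0$ in $C^\infty$ as $t\to0$. Also there is $c>0$ such that for every $x\in M_t$ the ball of radius $c\,r(x)$ about $x$ is uniformly bi-Lipschitz to a Euclidean ball.
\end{thm}
{\bf Proof:} We first build an approximate solution. Extend $\psi$ off $C$ by the retraction. Using Lemma 4 and a partition of unity, extend $u_0$ to the total space of the family so that near the vertex the form $\omega_{FS}+\dd u_0$ is $\dd(r^2+\psi)$. On $A_t$ put $\varphi_t(p)=\ep^2\varphi_A(p/t)$, so that
\[ \varphi_t=r^2+O(\ep^{3/2}r^{1/2}) .\]
Let $\tau=\ep^\sigma$, where $\sigma<1$ is so close to $1$ that $\sigma(5/4+\lambda)>5/4$. Define $\widetilde\omega$ to be $\dd\varphi_t$ where $r\leq\tau$, and $\omega_{FS}+\dd u_0$ where $r\geq2\tau$. In between, interpolate the potentials $\varphi_t$ and $r^2+\psi$ with a cut-off function of $r/\tau$. For small $t$ this is a Kahler form in the class $[\omega_{FS}]$.

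The logarithm of $c_0|\Omega_t|^2/\widetilde\omega^n$ is
\[
\begin{array}{ll}
O(r^\lambda) & \mbox{for } r\leq\tau,\\
O(\tau^\lambda+(\ep/\tau)^{3/2}) & \mbox{for } \tau\leq r\leq2\tau,\\
O((\ep/r)^{3/2}) & \mbox{for } r\geq2\tau .
\end{array}
\]
The first bound comes from $h=1+O(r^\kappa)$. The last holds because the logarithm vanishes on $M_0$, and $M_t$ differs from $M_0$ by a relative error $O((\ep/r)^\kappa)$. Define $F$ by $e^F\widetilde\omega^n=c_t|\Omega_t|^2$, with the constant $c_t$ chosen so that $\int e^F\widetilde\omega^n=\int\widetilde\omega^n$. Integrating the three bounds gives $c_t/c_0=1+O(\ep^{3/2})$.

Let $\|\cdot\|_{k,\delta}$ be the supremum over $x$ of $r(x)^{-\delta}$ times the scale-invariant $C^{k,\alpha}$ norm on a ball of radius comparable to $r(x)$. By the choice of $\sigma$,
\begin{equation}\label{err}
 \|F\|_{0,-5/4}=o(\ep^{5/4}) .
\end{equation}

Next we claim that the Laplacian of $\widetilde\omega$ satisfies, uniformly in $t$,
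\begin{equation}\label{lin}
 \|du\|_{1,-1/4}\leq C_1\|\Delta u\|_{0,-5/4} .
\end{equation}
By the Schauder estimates it is enough to bound $\sup r^{1/4}|du|$. If this fails, there are $t_j\to0$ and functions $u_j$ with $\|\Delta u_j\|_{0,-5/4}\to0$ and $\sup r^{1/4}|du_j|=1$, attained at $x_j$. Rescale by $r(x_j)$, subtract constants and pass to a subsequence. We get a non-constant harmonic function $u$ with $|du|\leq C r^{-1/4}$ on one of three spaces.

1) If $r(x_j)$ stays away from $0$, the space is the smooth part of $M_0$. Then $u$ is bounded, and integration by parts shows that it is constant.

2) If $r(x_j)\to0$ and $r(x_j)/\ep_j\to\infty$, it is $C-0$. Separation of variables and (\ref{gap}) show that $u$ is constant.

3) If $r(x_j)/\ep_j$ is bounded, it is $(A,\omega_A)$. Then $u$ has sublinear growth on a complete Ricci-flat manifold, so it is constant by the Cheng-Yau gradient estimate.

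\noindent This proves (\ref{lin}).

Finally write the equation $(\widetilde\omega+\dd u)^n=e^F\widetilde\omega^n$ as $\Delta u=e^F-1-Q(u)$. Here $Q$ collects the terms of degree at least two in $\dd u$, and the right side has integral zero for every $u$. If $\|du\|_{1,-1/4}$ and $\|du'\|_{1,-1/4}$ are at most $\eta\,\ep^{5/4}$, with $\eta$ small, then $\dd u$ and $\dd u'$ are $O(\eta)$ pointwise. So
\[ \|Q(u)-Q(u')\|_{0,-5/4}\leq C_2\,\eta\,\|du-du'\|_{1,-1/4} .\]
By (\ref{err}), (\ref{lin}) and the contraction principle there is a solution with $\|du\|_{1,-1/4}=o(\ep^{5/4})$. Then $\widetilde\omega+\dd u$ is Ricci-flat, so it equals $\omega_t$, and $|\omega_t-\widetilde\omega|\to0$ uniformly. This gives the last statement of the theorem. On a compact subset of $A$ the function $v_t=\ep^{-2}u$, normalized by a constant, tends to $0$ in $C^{2,\alpha}$. By elliptic regularity it tends to $0$ in $C^\infty$. \hfill Q.E.D.

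\section{Examples}
The manifold $M$ of Theorems 1 and 2 will be $M_t$ for any sufficiently small $t>0$. For $n=3$ it is a triple cover of $(\mathbb{P}^1)^3$, with $h^{1,1}=3$. For $n=6$ it is a quintic section of the cone over $LG(3,6)$, with $h^{1,1}=1$. We rescale $\Omega_A$ by a positive constant so that $Re\,\Omega_A$ is a calibration for $\omega_A$. Let $\gamma\in H_n(M_t,\mathbb{Z})$ be the class of $L$.

\subsection{Existence}
The obstruction space in Joyce's deformation theory vanishes for stable cones. So \cite[Theorem 7.9]{J2} gives the following statement.

\medskip\noindent
{\em Let $L$ be a compact SLag submanifold with stable conical singularities in a Kahler manifold with a holomorphic volume form. Let $(J^s,\omega^s,\Omega^s)$ be a smooth finite-dimensional family of such structures, not necessarily Ricci-flat, equal to the given one at $s=0$. Assume that $[\omega^s]$ vanishes on $H_2(L,\R)$ and that $\int_L Im\,\Omega^s=0$. Then for small $s$ there is a SLag submanifold $L^s$ for the structure $s$, isotopic to $L$ and with the same cones.}

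\medskip\noindent
Only the structure on a neighbourhood of $L$ enters this theorem and its proof.

\medskip\noindent
{\bf Proof of Theorem 1:} Fix a relatively compact neighbourhood $U$ of $L$ in $A$, and take any sequence $t_j\to0$. By Theorem 3 the pairs $(v_{t_j},h(t_jp))$ tend to $(0,1)$ in $C^\infty(\overline U)$. Pass to a subsequence that converges faster than any power of $1/j$ in every $C^k$ norm. Interpolating between consecutive terms by convex combinations, we get a smooth curve $(v^s,h^s)$ which equals $(0,1)$ for $s\leq0$ and the $j$-th term at $s=1/j$ (see \cite[2.8]{KM}). Each $h^s$ is holomorphic. For small $s$ put
\[ \omega^s=\dd(\varphi_A+v^s),\qquad \Omega^s=e^{-i\theta_s}h^s\Omega_A,\qquad \theta_s=\arg\int_Lh^s\Omega_A .\]
The forms $\omega^s$ are exact, so Joyce's theorem applies to the submanifold $L$ of Lemma 1. At $s=1/j$, for large $j$, it gives the required SLag submanifold of $M_{t_j}$, in the class $\gamma$. Since the sequence was arbitrary, such a submanifold $L_M$ exists for all small $t$.

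Now fix $t$ and apply the same theorem to $L_M$. The nearby Calabi-Yau structures form a smooth finite-dimensional family, and we can always adjust the phase of $\Omega$. We have $H_2(L_M,\R)=H_1(\Sigma,\R)$. For $n\geq6$ this is zero, so there is no further condition. For $n=3$ the condition holds when $[\omega]$ is proportional to $[\omega_t]$, because $L_M$ is Lagrangian for $\omega_t$. \hfill Q.E.D.

\subsection{Volume minimizers}
Let $t_j\to0$. Call Riemannian metrics $g_j$ on $M_{t_j}$ \emph{admissible} if $g_j/g_{t_j}\to1$ uniformly, and $\ep_j^{-2}g_j$ converges to the metric of $\omega_A$ in $C^\infty$ on compact subsets of $A$. By Theorem 3 this holds whenever each $g_j$ is chosen close enough to $g_{t_j}$.
\begin{lem}
Let $g_j$ be admissible, and let $T_j$ be an integral cycle of least $g_j$-mass in $\gamma$. Then the $T_j$ lie in a fixed compact subset of $A$ and converge to $L$ as varifolds. The supports converge in Hausdorff distance, and away from $0$ and $\infty$ the convergence is smooth with multiplicity one. In particular, for large $j$, $T_j$ meets the hypersurface $Re\,w=1/2$ transversally in a copy of $\Sigma$.
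\end{lem}
{\bf Proof:} Comparison with $L$ bounds the mass of $T_j$ by $(1+o(1))\,\ep_j^n\,vol(L)$. By the last part of Theorem 3, a minimizing cycle through $x$ has mass at least a constant times $r(x)^n$. So $r=O(\ep_j)$ on $T_j$, which is the first claim.

After rescaling, a subsequence converges to a compactly supported cycle $T$ of mass at most $vol(L)$. The periods of $\Omega_{t_j}$ on $T_j$ and on $L$ are equal. In the limit $\int_TRe\,\Omega_A=vol(L)$. So $T$ is calibrated, and $T=L$ by Lemma 2. No mass is lost, so we have convergence of varifolds. The rest follows from the monotonicity formula and Allard's theorem \cite{Al}. \hfill Q.E.D.

\medskip\noindent
{\bf Proof of Theorem 2 ii):} Suppose the statement fails for a sequence $t_j\to0$. Then there are admissible metrics $g_j$ and smooth immersed minimizers $T_j$ in $\gamma$. By Lemma 6, for large $j$ the part of $T_j$ where $Re\,w\geq1/2$ is a compact manifold with boundary $\Sigma=SU(3)/SO(3)$. But this is the Wu manifold. Its Stiefel-Whitney number $w_2w_3$ is not zero (see \cite{Ba}), so it is not a boundary.

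The last sentence of ii) follows from Theorem 1, since SLag submanifolds minimize volume. \hfill Q.E.D.

\subsection{The threefold}
Let $n=3$, and use angles $\theta_1,\theta_2,\theta_3$ on $\Sigma$, with $\sum\theta_i=0$. The cone $\Gamma$ has the Harvey-Lawson smoothings
\[ W_{1,s}=\{|z_1|^2-s=|z_2|^2=|z_3|^2,\ z_1z_2z_3\geq0\},\qquad s>0, \]
and $W_{2,s},W_{3,s}$, obtained by permuting the coordinates. Imagi \cite{Im} proved that a SLag integral current without boundary in $\C^3$, whose tangent cone at infinity is $\Gamma$ with multiplicity one, is a translate of $\Gamma$ or of some $W_{i,s}$.

The primitive $\frac12\sum|z_k|^2d\theta_k$ of the Kahler form restricts to $\frac s2d\theta_i$ on a cross-section of $W_{i,s}$. So the smoothings single out three rays $\R_+[d\theta_i]$ in $H^1(\Sigma,\R)$. They are attached in the same way to every unitary image of $\Gamma$.

Let $\mathcal{C}$ be the compact set of these images. Stability implies that a SLag cone which is close enough to $\mathcal{C}$, as a varifold, belongs to $\mathcal{C}$. Indeed its link is a smooth graph by Allard's theorem, and all infinitesimal deformations of the link come from unitary motions (see \cite{J2}). The density of $\Gamma$ is $\vartheta=\pi/\sqrt3$, which lies between $1$ and $2$.

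\medskip\noindent
{\bf Proof of Theorem 2 i):} Suppose the statement fails for a sequence $t_j\to0$. Then we can find polarized deformations of $M_{t_j}$, as small as we like, and smooth SLag submanifolds $T_j$ in $\gamma$. Lemma 6 applies to them. We work in $U$, with the rescaled structures. The Kahler forms there are exact, since they are cohomologous to multiples of $\omega_{t_j}$. A primitive restricts to a closed form on $T_j$. Let $y_j\in H^1(\Sigma,\R)$ be its class on the cross-section $Re\,w=1/2$.

We claim that along a subsequence $y_j\neq0$, and its direction converges to one of the rays $\R_+[d\theta_i]$. We will prove this by looking near the point $0$. The same argument near $\infty$, where the coordinates are $1/z_i$, makes the limit one of the rays $\R_+[-d\theta_i]$. The two sets of rays are disjoint, so the claim gives a contradiction.

Choose $R_j\to0$ so slowly that $T_j$, magnified by $R_j^{-1}$ about $0$, converges to $\Gamma$, and that $T_j$ is a small graph over $L$ between the radius $R_j$ and the cross-section. Let $m_j(x,\rho)$ be the volume of $T_j$ in the ball $B(x,\rho)$, divided by that of a flat $3$-ball of radius $\rho$. By monotonicity $m_j(x,\rho)\leq\vartheta+o(1)<2$ for $|x|,\rho\leq R_j$. In particular $T_j$ is embedded there.

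Fix a small $\eta>0$. Let $\rho_j$ be the least radius for which $m_j(x_j,\rho_j)\geq\vartheta-\eta$ at some point with $|x_j|\leq R_j$. It is positive because $T_j$ is smooth. The convergence to $\Gamma$ gives $\rho_j/R_j\to0$ and $|x_j|/R_j\to0$.

For $\rho_j\leq\rho\leq R_j$ the ratio $m_j(x_j,\rho)$ stays within $2\eta$ of $\vartheta$. Let $\delta>0$ be small. By monotonicity and compactness, if $\eta$ is small and $\Lambda$ is large, then at every scale $\rho\in[\Lambda\rho_j,R_j/\Lambda]$ about $x_j$ the submanifold $T_j$ is $\delta$-close to some SLag cone. At the top scale it is close to $\Gamma$. Since $\mathcal{C}$ is isolated among SLag cones, continuity in $\rho$ shows that $T_j$ is $\delta$-close to $\mathcal{C}$ at all these scales. By Allard's theorem this part of $T_j$ is a product of $\Sigma$ with an interval, and each annulus is a small graph over a cone in $\mathcal{C}$. So the class $y_j$ and the three rays are carried unchanged from the cross-section down to the scale $\Lambda\rho_j$.

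Now magnify by $\rho_j^{-1}$ about $x_j$. A subsequence converges to a SLag current $W$ in $\C^3$. Its tangent cones at infinity lie in $\mathcal{C}$, and by Simon's theorem \cite{Si} there is only one. By the choice of $\rho_j$, all volume ratios of $W$ at radius $1/2$ are at most $\vartheta-\eta$. So $W$ is not a translate of a cone in $\mathcal{C}$. By Imagi's theorem it is, up to a unitary motion and a translation, one of the $W_{i,s}$.

The periods of $y_j$ are symplectic areas of small discs, so $\rho_j^{-2}y_j$ converges to the corresponding class of $W$. This is a non-zero point of one of the three rays, and the claim is proved. \hfill Q.E.D.

\medskip\noindent
{\bf Remark}: For $n=3$ we used the polarization in both theorems, and we make no claim for the other Kahler classes of $M$. Our negative answer to question B) for unrestricted deformations is therefore in dimension six. Is there a Calabi-Yau threefold for which it is negative for all nearby Kahler classes as well? A degeneration with the same local model and with $h^{1,1}=1$ would give one.

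\end{document}
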